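\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\deq}{\mathrel{\mathop:}=}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks*}{Remarks}

\begin{document}

\title{Domain Wall Melting in the Quantum Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the isotropic spin-$\frac12$ Heisenberg chain, started from two half-chains that are polarized in different directions. No large-spin or mean-field limit is taken. If the two directions are not opposite, we prove that the magnetization converges, on the scale $\sqrt t$, to the self-similar solution of the Landau-Lifshitz equation with step initial data. If they are opposite, there is no such solution. In this case we prove that the number of spins that have crossed the wall at time $t$ is of exact order $\sqrt{t\log t}$, and we determine the tails of the profile up to constants. The melting of the wall is therefore faster than diffusive, but slower than every power $t^{1/2+\epsilon}$.
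\end{abstract}

\section{Introduction}

This paper asks how far classical spin dynamics describes a quantum spin system whose Hamiltonian contains no small parameter. Fr\"ohlich, Knowles and Lenzmann \cite{FKL} proved Egorov-type theorems for quantum spins in the large-spin limit and in the mean-field limit; for the latter see also \cite{MPS}. The Landau-Lifshitz equation
\begin{equation}\label{LL}
\partial_t M \;=\; M\wedge\partial_x^2 M\,,\qquad M(t,x)\in\mathbb S^2\,,
\end{equation}
arises there only from a further, formal expansion. For spin $\frac12$ and nearest-neighbor exchange, the evolution of two-magnon wave packets was recently analyzed in \cite{KNPP}. We consider the same chain, with Hamiltonian
\begin{equation}\label{H}
H\;=\;\frac12\sum_{x\in\Z}(1-\sigma_x\cdot\sigma_{x+1})\,,
\end{equation}
and start it from a \emph{domain wall}: all spins on the left point in one direction, all spins on the right in another. The only large parameter is the time.

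The best known case is the antiparallel wall $\cdots\uparrow\uparrow\uparrow\downarrow\downarrow\downarrow\cdots$. Let $K_0$ be the number of up spins that have crossed to the right half. Its growth has been debated since the simulations of Gobert, Kollath, Schollw\"ock and Sch\"utz \cite{GKSS}, which suggested a law close to $t^{3/5}$. Ljubotina, \v Znidari\v c and Prosen \cite{LZP} observed diffusive spreading for tilted walls, with the antiparallel wall as an exception. Misguich, Mallick and Krapivsky \cite{MMK} argued that the data are also compatible with $t^{1/2}$, and St\'ephan's exact formula for the return probability \cite{Ste} pointed the same way. Gamayun, Miao and Ilievski \cite{GMI} found logarithmically enhanced diffusion for the classical equation \eqref{LL} and proposed that the quantum chain behaves alike; see also \cite{MPP}. Exact formulas for the leading particle are derived in \cite{STW}. We know of no proof that determines even the exponent of $K_0$, nor of a derivation of \eqref{LL} from \eqref{H} for discontinuous data.

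We prove that a wall of angle $\vartheta<\pi$ follows the self-similar solution of \eqref{LL}, and that for $\vartheta=\pi$
\begin{equation}\label{law}
c\,\sqrt{t\log t}\;\le\;\av{K_0}_t\;\le\;C\,\sqrt{t\log t}\,.
\end{equation}
The two results fit together. The classical solution has width proportional to $\sqrt{t\abs{\log(\pi-\vartheta)}}$ as $\vartheta\to\pi$, and \eqref{law} says that quantum fluctuations cut off this divergence at a negative power of $t$.

We use the Lax operator of the chain \cite{Sut,Fad}, but neither Bethe vectors nor any hypothesis on their completeness. The first result and the lower bound in \eqref{law} come from an approximate scattering relation between operator-valued Jost solutions, combined with complex analysis. For the upper bound we send an auxiliary spin of magnitude about $\sqrt{t/\log t}$ through the chain. This produces one of the conserved charges of \cite{IMP}, in a manifestly positive form. Charges of this kind control rough solutions of classical integrable equations \cite{KVZ,KT}. The main new step is an exact identity for this charge weighted by a function of the height profile (Lemma \ref{lem:identity}). It was suggested by the bicycle transformation of vortex filaments \cite{Tab}.

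Sect.~\ref{sec:chains} introduces the quantum and classical chains and proves the scattering relation. Tilted walls are treated in Sect.~\ref{sec:tilted}, where the result is Theorem \ref{thm:tilted}. Sect.~\ref{sec:anti} treats the antiparallel wall and contains our main result, Theorem \ref{thm:main}.

\section{Quantum and Classical Spin Chains}\label{sec:chains}

\subsection{A chain of quantum spins}

Fix unit vectors $e_\pm\in\C^2$. Let $m_\pm\deq\scalar{e_\pm}{\sigma e_\pm}\in\mathbb S^2$, where $\sigma$ is the vector of Pauli matrices, and let $\vartheta\in(0,\pi]$ be the angle between $m_-$ and $m_+$. With $e^\perp\deq(-\bar e_2,\bar e_1)$ we write
\begin{equation*}
e_-\;=\;a\,e_++a'e_+^\perp\,,\qquad \abs a=\cos(\vartheta/2)\,,\quad\abs{a'}=\sin(\vartheta/2)\,.
\end{equation*}
The domain wall is the product vector $\Omega\deq\bigotimes_{x\le0}e_-\otimes\bigotimes_{x>0}e_+$. A vector is \emph{local} if it is obtained from $\Omega$ by an operator acting on finitely many sites. The Hilbert space $\mathscr H$ is the completion of the space of local vectors.

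Let $P_x$ exchange the spins at $x$ and $x+1$, and put $h_x\deq1-P_x$. Then $H=\sum_xh_x$, and the sum is finite on local vectors. A local vector $\phi$ satisfies $\norm{H^k\phi}\le C^{k+1}k!$, so the local vectors form a core on which $H$ is essentially self-adjoint.

Throughout, $\psi$ is a fixed local unit vector, for instance $\Omega$. We set $\psi_t\deq e^{-itH}\psi$ and write $\av{\,\cdot\,}_t$ for the expectation in $\psi_t$. Positive constants $c,C,v$ depend only on $e_\pm$ and $\psi$. Since $h_x^2=2h_x$, conservation of energy gives
\begin{equation}\label{energy}
\sum_x\norm{h_x\psi_t}^2\;=\;2\scalar\psi{H\psi}\;\le\;C\,.
\end{equation}
Let $p_x$ project the spin at $x$ onto $e_-^\perp$ if $x\le0$, and onto $e_+^\perp$ if $x>0$. Fully polarized states are stationary, so the Lieb-Robinson bound \cite{LR} gives
\begin{equation}\label{LR}
\av{p_x}_t\;\le\;Ce^{-\abs x}\qquad\text{for }\abs x\ge vt\,.
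\end{equation}

\subsection{A chain of classical spins}

The self-similar solutions of \eqref{LL} go back to \cite{LRT}. We use the following result of Guti\'errez, Rivas and Vega \cite[Theorem 1]{GRV}. Let $0<\vartheta<\pi$ and define $c_0>0$ by
\begin{equation}\label{angle}
\cos(\vartheta/2)\;=\;e^{-\pi c_0^2/2}\,.
\end{equation}
Then there is a smooth curve $g:\R\to\R^3$ with unit tangent $m=g'$ and curvature $\abs{m'}=c_0$ such that $\gamma(t,x)=\sqrt t\,g(x/\sqrt t)$ solves $\partial_t\gamma=\partial_x\gamma\wedge\partial_x^2\gamma$, and
\begin{equation}\label{asym}
g(\xi)=m_\pm\xi+O(\abs\xi^{-1})\,,\qquad m(\xi)=m_\pm+O(\abs\xi^{-1})\qquad(\xi\to\pm\infty)\,.
\end{equation}
Thus $M(t,x)\deq m(x/\sqrt t)$ solves \eqref{LL} with the step $m_{\operatorname{sgn}x}$ as initial data. The equation for $\gamma$ reads $g-\xi m=2m\wedge m'$, whence
\begin{equation}\label{hyperbola}
\abs{\gamma(t,x)}\;=\;\sqrt{x^2+4c_0^2t}\,.
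\end{equation}

We need the Jost solutions of $M$. Let $\tau$ be another copy of the Pauli matrices, and put
\begin{equation*}
b(z)\;\equiv\;b(z;t,x)\;\deq\;e^{-zx+itz^2}\,.
\end{equation*}

\begin{lemma}\label{lem:classical}
Let $0<\vartheta<\pi$. There is a $2\times2$ matrix $T(z;t,x)=T(z\sqrt t;1,x/\sqrt t)$ that is entire in $z$, unitary for $z\in i\R$, equal to $1$ at $z=0$, and satisfies
\begin{equation*}
\partial_xT=\tfrac z2(\tau\cdot M-1)\,T\,,\qquad\det T=b\,.
\end{equation*}
The vectors $\hat u^\pm\deq Te_\pm$ and $\hat v^\pm\deq b^{-1}Te_\pm^\perp$ obey $\abs{\hat u^-},\abs{\hat v^+}\le1$ for $\re z\ge0$, and $\abs{\hat u^+},\abs{\hat v^-}\le1$ for $\re z\le0$.
\end{lemma}

\begin{proof}
Equation \eqref{LL} is the compatibility condition \cite{Tak} of $\partial_xT=AT$ and $\partial_tT=BT$, where
\begin{equation*}
A=\tfrac z2(\tau\cdot M-1)\,,\qquad B=\tfrac z2\,\tau\cdot(M\wedge\partial_xM)-\tfrac{iz^2}2(\tau\cdot M-1)\,.
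\end{equation*}
Since $\abs{\partial_xM}=c_0/\sqrt t$ is integrable at $t=0$, and $M$ converges boundedly to the step, the system has a continuous solution on $t\ge0$ with $T(z;0,0)=1$. Scaling, analyticity and the value of the determinant are immediate. Moreover $T(-\bar z)^*=T(z)^{-1}$, which gives the unitarity and $\hat v^\pm(z)=\hat u^\pm(-\bar z)^\perp$.

For $x<0$ we have $\hat u^-(z;0,x)=e_-$. By \eqref{asym} and $M\wedge\partial_xM=\partial_t\gamma$, the vector $I(s)\deq\int_0^sBe_-\,ds'$ tends to zero as $x\to-\infty$, uniformly for $s\le t$. Now $y\deq\hat u^--e_--I$ solves $\partial_sy=By+BI$ with $y(0)=0$, so Gr\"onwall's inequality shows that $\hat u^-(z;t,x)\to e_-$ as $x\to-\infty$. For $\re z\ge0$ the norm $\abs{\hat u^-}$ is nonincreasing in $x$, hence at most $1$. The argument for $\hat u^+$ is the same.
\end{proof}

\subsection{An auxiliary spin}

We add to the chain a spin $J=(J^1,J^2,J^3)$ of magnitude $j$, acting on $\C^N$ with $N=2j+1$, and call it the \emph{carrier}. For $\zeta\ne\pm N/2$ define
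\begin{equation*}
L_x\;\deq\;\frac{R_x}{\zeta+N/2}\,,\qquad R_x\;\deq\;\zeta+\tfrac12+J\cdot\sigma_x\,.
\end{equation*}
The operator $L_x$ equals $1$ if the carrier and the spin at $x$ have total spin $j+\frac12$, and $(\zeta-N/2)/(\zeta+N/2)$ otherwise. It is a contraction for $\re\zeta\ge0$ and unitary for $\re\zeta=0$.

From $i\sigma_x\wedge\sigma_{x+1}=(\sigma_{x+1}-\sigma_x)P_x$ we get $[R_x,R_{x+1}]=(R_{x+1}-R_x)P_x$. This is Sutherland's equation $[P_x,R_{x+1}R_x]=R_{x+1}-R_x$. Multiplying it by $R_{x+1}^{-1}$ from the left and by $R_x^{-1}$ from the right, we find
\begin{equation}\label{G}
G_x\;\deq\;L_xh_xL_x^{-1}+\frac{1-L_x^{-1}}{\zeta+N/2}\;=\;L_{x+1}^{-1}h_xL_{x+1}+\frac{1-L_{x+1}^{-1}}{\zeta+N/2}\,.
\end{equation}
Let $H_x\deq H-h_x+G_x$. This is the Hamiltonian of the chain with the carrier inserted as an integrable impurity, as in \cite{AJ}. The first form of $G_x$ and the second form of $G_{x-1}$ give
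\begin{equation}\label{zc}
H_xL_x\;=\;L_xH_{x-1}\,.
\end{equation}
For $\re\zeta\ge0$ let the carrier enter from the left, fully polarized along $m_-$:
\begin{equation*}
U^-_x\phi\;\deq\;L_xL_{x-1}L_{x-2}\cdots\big(e_-^{\otimes2j}\otimes\phi\big)\,.
\end{equation*}
On local vectors only finitely many factors act nontrivially, so $U_x^-$ extends to a contraction $\mathscr H\to\C^N\otimes\mathscr H$. It satisfies
\begin{equation}\label{intertwine}
U_x^-H\;=\;H_xU_x^-\,.
\end{equation}
Indeed, let $\phi$ be local and $x$ far to the left. The carrier and the spins at $x$, $x+1$ are then parallel, so $G_x$ and $h_x$ vanish and \eqref{intertwine} holds on $\phi$. By \eqref{zc} it holds on $\phi$ for all $x$. Since $H_x-H$ is bounded, it extends to the domain of $H$.

\subsection{Jost operators and the scattering relation}\label{sec:jost}

In this subsection $N=2$, $J=\tau/2$ and $\zeta=1/z$. With the exchange operator $\Theta_x=\frac12(1+\tau\cdot\sigma_x)$,
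\begin{equation*}
L_x(z)=\frac{1+z\Theta_x}{1+z}=L_x(-z)^{-1}\,,\qquad G_x(z)=L_x(z)h_xL_x(z)^{-1}-\frac{z^2}{1-z^2}\,(1-\Theta_x)\,.
\end{equation*}
Besides $U_x^-(z)$, which is defined for $\re z\ge0$, we introduce
\begin{align*}
U^+_x(z)\phi&\;\deq\;L_{x+1}(-z)L_{x+2}(-z)\cdots(e_+\otimes\phi)\,,&&\re z\le0\,,\\
V^+_x(z)\phi&\;\deq\;(1-z\Theta_{x+1})(1-z\Theta_{x+2})\cdots(e_+^\perp\otimes\phi)\,,&&\re z>\abs z^2\,.
\end{align*}
Like $U_x^-$, the operator $U_x^+$ is a contraction, and it obeys $U_x^+=L_xU_{x-1}^+$ and $U_x^+H=H_xU_x^+$. Both are strongly continuous in $z$ on their closed half-planes and analytic inside.

\begin{lemma}\label{lem:V}
The product defining $V_x^+(z)$ converges strongly and is analytic in $z$. We have
\begin{equation*}
\norm{V_x^+}\le\sqrt2\,,\qquad(1-z)V_x^+=L_xV_{x-1}^+\,,\qquad V_x^+H=(H_x+\varepsilon(z))V_x^+\,,
\end{equation*}
where $\varepsilon(z)\deq z^2/(1-z)$. Moreover, $\norm{V_0^+\psi-e_+^\perp\otimes\psi}\le C\abs z/\sqrt{\re z}$.
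\end{lemma}

\begin{proof}
Regard a finite product as a $2\times2$ matrix with operator entries. The map $\tau\mapsto-\tau$ permutes the entries up to sign. It reverses the order of the factors, because different factors act on different sites, and it sends $1-z\Theta_y$ to $L_y(z/(1-z))$. The latter is a contraction when $\re z\ge\abs z^2$. Hence each entry of the product is a contraction, which gives the bound $\sqrt2$.

Let $\phi$ be local and $x$ far to the right. Let $\phi_*\deq e_+^\perp\otimes\phi$, and let $\phi_y$ be $e_+\otimes\phi$ with the spin at $y$ changed from $e_+$ to $e_+^\perp$. Then
\begin{equation}\label{onemagnon}
V_x^+\phi\;=\;\phi_*-z\sum_{y>x}(1-z)^{y-x-1}\phi_y\,.
\end{equation}
Since $1-\abs{1-z}^2\ge\re z$, the second term has norm at most $\abs z\norm\phi/\sqrt{\re z}$. Convergence, analyticity and the last claim follow. The recursion in $x$ holds because $L_x(1-z\Theta_x)=1-z$.

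For the same $x$ we have $h_xL_{x+1}V_x^+\phi=(1-z)h_xV_{x+1}^+\phi=0$. So the second form in \eqref{G} gives $G_xV_x^+\phi=-\varepsilon(z)(\phi_*-\phi_{x+1})$. Use $2-(1-z)-(1-z)^{-1}=-\varepsilon(z)$ at the sites $y>x+1$, and $\varepsilon(z)-z^2=z\varepsilon(z)$ at $y=x+1$. We find that $G_x+\sum_{y>x}h_y$ acts on \eqref{onemagnon} as $-\varepsilon(z)$. The bonds to the left of $x$ commute with $V_x^+$. This proves the intertwining relation on $\phi$ for large $x$, and it extends as \eqref{intertwine} did.
\end{proof}

The classical solutions satisfy $\hat u^-=a\hat u^++a'b\,\hat v^+$. The next lemma is the quantum version. The operator $V^+$ has to be evaluated slightly off the imaginary axis. We set
\begin{equation*}
\eta\;\deq\;t^{-3/4}\,,\qquad k_0\;\deq\;5t^{-2/5}\,.
\end{equation*}
For large $t$, the operator $V_x^+(z+\eta)$ is defined whenever $\re z\ge0$ and $\abs z\le k_0$.

\begin{lemma}\label{lem:scatter}
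For large $t$, $\abs x\le t^{3/5}$ and $z\in i\R$ with $\abs z\le k_0$,
\begin{equation*}
\big\lVert U_x^-(z)\psi_t-a\,U_x^+(z)\psi_t-a'\,b(z;t,x)\,V_x^+(z+\eta)\psi_t\big\rVert\;\le\;Ct^{-1/40}\,.
\end{equation*}
\end{lemma}

\begin{proof}
Let $z'\deq z+\eta$. For $0\le s\le t$ and $\abs y\le t^{3/5}$ put
\begin{equation*}
Y_y(s)\deq a'(1-z')^ye^{is\varepsilon(z')}V_y^+(z')\psi_s\,,\qquad W_y(s)\deq U_y^-(z)\psi_s-aU_y^+(z)\psi_s-Y_y(s)\,.
\end{equation*}
In this range $(1-z')^ye^{is\varepsilon(z')}=b(z;s,y)(1+O(t^{-3/20}))$, and $\abs b=1$. So $Y_y$ and $W_y$ are bounded, and it suffices to estimate $W_x(t)$.

By Lemma \ref{lem:V}, $W_y=L_y(z)W_{y-1}+O(\eta)$, and $L_y(z)$ is unitary. Hence
\begin{equation}\label{space}
\big|\norm{W_y(s)}-\norm{W_0(s)}\big|\;\le\;C\eta\abs y\;\le\;Ct^{-3/20}\,.
\end{equation}
Since $\psi$ is local, $U_0^\pm(z)\psi=e_\pm\otimes\psi+O(\abs z)$. With the last claim of Lemma \ref{lem:V} and $e_-=ae_++a'e_+^\perp$, this gives $\norm{W_0(0)}\le Ck_0/\sqrt\eta\le Ct^{-1/40}$.

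The intertwining relations give
\begin{equation*}
i\partial_sW_y\;=\;H_y(z)W_y+\big(G_y(z)-G_y(z')\big)Y_y\,.
\end{equation*}
Here $H_y(z)$ is self-adjoint, and $G_y(z')-G_y(z)=\eta[\Theta_y,h_y]+O(\eta k_0)$. Therefore
\begin{equation*}
\partial_s\norm{W_y}^2\;\le\;C\eta\big(\norm{h_yW_y}+\norm{h_yY_y}+k_0\big)\;\le\;C\eta\big(\norm{h_y\psi_s}+k_0\big)\,.
\end{equation*}
In the last step we used that each of $U_y^\pm$ and $V_y^+$ commutes with $h_y$ once its first factor, which is $1+O(k_0)$, is removed. Integrate over $s$ and average over $\abs y\le t^{3/5}$. By \eqref{energy} the average of $\norm{h_y\psi_s}$ is at most $Ct^{-3/10}$. So the average of $\norm{W_y(t)}^2$ is at most $Ct^{-1/20}$, and \eqref{space} completes the proof.
\end{proof}

\section{Tilted Walls}\label{sec:tilted}

We can now show that a tilted wall evolves classically. In particular, the macroscopic magnetization has no fluctuations in the limit.

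\begin{theorem}\label{thm:tilted}
Let $0<\vartheta<\pi$, let $\psi$ be a local unit vector, and let $m$ be the self-similar profile in \eqref{asym}. Then for every $f\in C_c(\R)$ and $\alpha=1,2,3$,
\begin{equation*}
\lim_{t\to\infty}\bigg\lVert\bigg(\frac1{\sqrt t}\sum_{x\in\Z}f\Big(\frac x{\sqrt t}\Big)\sigma_x^\alpha-\int_\R f(\xi)\,m^\alpha(\xi)\,d\xi\bigg)\psi_t\bigg\rVert\;=\;0\,.
\end{equation*}
\end{theorem}

\begin{proof}
All estimates below are uniform for $x/\sqrt t$ in a bounded set. Define
\begin{equation*}
V_x^-(z)\phi\;\deq\;(1+z\Theta_x)(1+z\Theta_{x-1})\cdots(e_-^\perp\otimes\phi)\,,
\end{equation*}
which is the image of $V^+$ under $y\mapsto1-y$, $z\mapsto-z$. By this reflection, Lemma \ref{lem:scatter} also holds with $+$ and $-$ interchanged, $z+\eta$ replaced by $z-\eta$, and $a,a'$ replaced by the coefficients of $e_+$ in the basis $e_-,e_-^\perp$.

Let $u^\pm(z)$ and $v^\pm(z)$ be the vectors in $\C^2$ obtained by pairing $U_x^\pm(z)\psi_t$ and $V_x^\pm(z)\psi_t$ with $\psi_t$. On the two halves $\pm\re z\ge0$ of the disc $\abs z\le k_0$, define $2\times2$ matrices $F_\pm(z)$ by
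\begin{equation*}
F_\pm(z)\,\hat u^\mp(z)=u^\mp(z)\,,\qquad F_\pm(z)\,\hat v^\pm(z)=v^\pm(z\pm\eta)\,.
\end{equation*}
By Lemma \ref{lem:classical}, $\abs{\det(\hat u^\mp,\hat v^\pm)}=\abs a\neq0$. So $F_\pm$ are analytic, continuous up to the boundary, and bounded by $C$.

On the imaginary axis, $\hat u^-=a\hat u^++a'b\hat v^+$ and Lemma \ref{lem:scatter} give $F_+\hat u^+=u^++O(t^{-1/40})$. The reflected lemma gives $F_-\hat u^-=u^-+O(t^{-1/40})$. There $\hat u^\pm$ are unit vectors with $\abs{\det(\hat u^-,\hat u^+)}=\abs{a'}\ne0$. Hence $F_+-F_-=O(t^{-1/40})$ on the axis.

Let $F$ equal $F_\pm$ on the open half-discs. Adding Cauchy's formulas for the two halves, we get
\begin{equation*}
F(z)\;=\;\frac1{2\pi i}\oint_{\abs w=k_0}\frac{F(w)}{w-z}\,dw+\frac1{2\pi i}\int_{-ik_0}^{ik_0}\frac{F_-(w)-F_+(w)}{w-z}\,dw\,.
\end{equation*}
Suppose that $\abs z\le2t^{-1/2}$ and $\abs{\re z}\ge t^{-2}$. The first integral differs from its value $F_0$ at $z=0$ by $O(t^{-1/10})$. The second is $O(t^{-1/40}\log t)$. Thus $F(z)=F_0+o(1)$ for such $z$.

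To identify $F_0$, telescope the product $U_x^-$. By \eqref{LR},
\begin{equation*}
\norm{U_x^-(z)\psi_t-e_-\otimes\psi_t}\;\le\;\sum_{y\le x}\norm{(L_y(z)-1)\,e_-\otimes\psi_t}\;\le\;Ct\abs z\,.
\end{equation*}
So at $z=t^{-2}$ both $u^-$ and $\hat u^-$ equal $e_-+o(1)$, and therefore $F_0e_-=e_-+o(1)$. The point $z=-t^{-2}$ gives $F_0e_+=e_++o(1)$ in the same way. We conclude that $F_0=1+o(1)$.

Now evaluate $U_x^\pm$ at $z=it^{-1/2}\mp t^{-2}$. Put $\xi_x\deq x/\sqrt t$ and $\varphi^\pm(\xi)\deq T(i;1,\xi)e_\pm$. We have shown that $u^\pm=\varphi^\pm(\xi_x)+o(1)$. Since $\varphi^\pm$ are unit vectors and $U_x^\pm$ are contractions, it follows that
\begin{equation*}
U_x^\pm\psi_t\;=\;\varphi^\pm(\xi_x)\otimes\psi_t+o(1)\qquad\text{in norm.}
\end{equation*}
The recursion $U_x^\pm=L_xU_{x-1}^\pm$ then yields
\begin{equation*}
\sqrt t\,(U_x^\pm-U_{x-1}^\pm)\psi_t\;=\;\tfrac i2(\tau\cdot\sigma_x-1)\,\varphi^\pm(\xi_x)\otimes\psi_t+o(1)\,,
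\end{equation*}
whereas $\partial_\xi\varphi^\pm=\frac i2(\tau\cdot m-1)\varphi^\pm$. Pair both equations with a test function $\chi^\pm\in C_c^1(\R;\C^2)$, sum by parts, and subtract. This gives
\begin{equation*}
\frac1{\sqrt t}\sum_x\scalar{\chi^\pm(\xi_x)}{\tau\varphi^\pm(\xi_x)}\cdot\big(\sigma_x-m(\xi_x)\big)\psi_t\;\longrightarrow\;0\,.
\end{equation*}
The vectors $\varphi^\pm$ form a smooth basis of $\C^2$. For $f\in C_c^1$ we may thus choose $\chi^\pm$ with $\sum_\pm|\varphi^\pm\rangle\langle\chi^\pm|=\frac12f\tau^\alpha$. Adding the two limits proves the claim for such $f$, and the general case follows by uniform approximation.
\end{proof}

\section{The Antiparallel Wall}\label{sec:anti}

\subsection{The height function and the main result}

From now on $e_-=\,\uparrow$ and $e_+=\,\downarrow$, so that $a=0$. Let $n_x^-$ be the number of down spins at the sites $\le x$, and $n_x^+$ the number of up spins at the sites $>x$. We call $\psi$ \emph{neutral} if $n_0^-\psi=n_0^+\psi$. This holds for $\Omega$ and is preserved in time. The number of reversed spins beyond the bond $(x,x+1)$, and the height at that bond, are
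\begin{equation*}
K_x\;\deq\;\begin{cases}n_x^+\,,&x\ge0\,,\\ n_x^-\,,&x<0\,,\end{cases}\qquad\qquad\Gamma_x\;\deq\;x+2n_x^+\,.
\end{equation*}
We have $\Gamma_{x-1}-\Gamma_x=\sigma_x^3$. On neutral configurations $\Gamma_x=\abs x+2K_x$, and $K_x$ decreases by $0$ or $1$ with each step away from the origin.

\begin{theorem}\label{thm:main}
Let $\psi$ be a neutral local unit vector, and put $\ell\deq\sqrt{t\log t}$. There are constants $c,C>0$ such that the following holds for all sufficiently large $t$.
\begin{itemize}
\item[(i)] For $\abs x\le t^{3/5}$,
\begin{equation*}
\Big\langle\ind\Big(K_x\le\frac{c\,\ell^2}{\abs x+\ell}\Big)\Big\rangle_t\;\le\;t^{-c}\,.
\end{equation*}
\item[(ii)] For all $x\in\Z$,
\begin{equation*}
\av{K_x}_t\;\le\;\frac{C\,\ell^2}{\abs x+\ell}\,.
\end{equation*}
\end{itemize}
In particular, $\av{K_0}_t$ is of exact order $\sqrt{t\log t}$.
\end{theorem}

\begin{remarks*}
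1. With different constants, the theorem implies
\begin{equation*}
\sqrt{x^2+c\,t\log t}\;\le\;\av{\Gamma_x}_t\;\le\;\sqrt{x^2+C\,t\log t}\qquad(\abs x\le t^{3/5})\,.
\end{equation*}
This is the classical shape \eqref{hyperbola}, with $c_0^2$ of order $\log t$.\\
2. The logarithmic derivative of $\sqrt{t\log t}$ is $\frac12+\frac1{2\log t}$, which equals $0.6$ near $t=150$. This offers an explanation of the exponent seen in simulations.\\
3. Complex conjugation shows that the theorem also holds for the antiferromagnet $-H$.\\
4. We do not prove that $\av{K_0}_t/\ell$ converges. The mean direction of $\sqrt t$ spins fluctuates by $t^{-1/4}$, and putting $\pi-\vartheta=t^{-1/4}$ in \eqref{angle} suggests the limit shape $(x^2+\frac2\pi t\log t)^{1/2}$. This remains a conjecture.
\end{remarks*}

\subsection{The lower bound}

We use the carrier of Sect.~\ref{sec:jost}. Each reversed spin can attenuate it only by a limited amount, while Lemma \ref{lem:scatter} forces a total attenuation by a power of $t$.

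\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
The reflection $y\mapsto1-y$, combined with a flip of all spins, preserves the hypotheses and maps $K_x$ to $K_{-x}$. So we may assume that $x\le0$ and replace $K_x$ by $n_x^-$.

Let $r\deq(\abs x+\ell)/t$. Consider the square $S\deq\{0\le\re z\le r,\ r\le\im z\le2r\}$ and the disc $D$ with center $z_0\deq r(1+3i)/2$ and radius $r/4$. For large $t$ we have $\abs z\le k_0$ on $S$. Also
\begin{equation*}
\log\abs{b(z)}\;=\;-(x+2t\im z)\re z\;\le\;-tr\re z\qquad\text{on }S\,.
\end{equation*}
Since $tr^2\ge\log t$, it follows that $\abs b\le1$ on $S$ and $\abs b\le t^{-1/4}$ on $D$.

The analytic function $W(z)\deq U_x^-(z)\psi_t-a'b(z)V_x^+(z+\eta)\psi_t$ has norm at most $3$ on $S$. By Lemma \ref{lem:scatter} its norm is at most $Ct^{-1/40}$ on the left side of $S$. The harmonic measure of this side, seen from $D$, is bounded below by an absolute constant. Since $\log\norm W$ is subharmonic, there is $c_1>0$ such that for large $t$
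\begin{equation}\label{attenuation}
\norm{U_x^-(z)\psi_t}\;\le\;t^{-c_1}\qquad(z\in D)\,.
\end{equation}

Let $A(z)$ be the component of $U_x^-(z)$ in which the carrier ends up in the state $\uparrow$. It is a contraction on $\mathscr H$ that commutes with $n_x^-$. Given $p>0$, let $\chi\deq\ind(n_x^-\le p)\psi_t$, and suppose that $\norm\chi\ge t^{-c_1/2}$. The function
\begin{equation*}
\phi(z)\;\deq\;\frac{\scalar\chi{A(z)\chi}}{\norm\chi^2}\;=\;\frac{\scalar\chi{A(z)\psi_t}}{\norm\chi^2}
\end{equation*}
is analytic and bounded by $1$ for $\re z>0$. By \eqref{attenuation} it is at most $t^{-c_1/2}$ on $D$. The Green function $\log\abs{(z+\bar z_0)/(z-z_0)}$ is at most $\log5$ on $\partial D$. Comparing it with the nonnegative superharmonic function $-\log\abs\phi$, we obtain, as $\epsilon\downarrow0$,
\begin{equation}\label{green}
-\log\abs{\phi(\epsilon)}\;\ge\;\frac{c_1\log t}{2\log5}\,\log\Big|\frac{\epsilon+\bar z_0}{\epsilon-z_0}\Big|\;=\;\frac{c_1\log t}{5\log5}\,\frac\epsilon r+o(\epsilon)\,.
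\end{equation}

On the other hand, $L_y(\epsilon)$ exchanges the carrier and the spin at $y$ with probability $\epsilon/(1+\epsilon)$, and does nothing otherwise. So in the basis of spin configurations $A(\epsilon)$ has nonnegative entries, and its row and column sums are at most $1$. If no down spin is exchanged, the configuration does not change. Hence on the subspace $n_x^-\le p$ the diagonal entries are at least $(1+\epsilon)^{-p}\ge1-p\epsilon$. Schur's test gives $\norm{1-A(\epsilon)}\le2p\epsilon$ on that subspace, and thus $\abs{\phi(\epsilon)}\ge1-2p\epsilon$.

Together with \eqref{green} this shows that
\begin{equation*}
p\;\ge\;\frac{c_1}{10\log5}\,\frac{\log t}r\;=\;\frac{c_1}{10\log5}\,\frac{\ell^2}{\abs x+\ell}\,.
\end{equation*}
For every smaller $p$ we must therefore have $\norm\chi^2<t^{-c_1}$.
\end{proof}

\subsection{A conserved charge and a weighted identity}

We now take $\zeta=0$ and any $N\ge2$. Then
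\begin{equation*}
L_x\;=\;\frac{1+2J\cdot\sigma_x}N\;=\;1-2\Pi_x\,,
\end{equation*}
where $\Pi_x$ is the projection onto total spin $j-\frac12$. So $U_x^-$ is an isometry. The vectors $\Psi_x\deq U_x^-\psi_s$ satisfy $\Psi_x=L_x\Psi_{x-1}$ and $i\partial_s\Psi_x=H_x\Psi_x$, with $H_x$ self-adjoint. Define
\begin{equation*}
q_x\;\deq\;\norm{\Pi_x\Psi_x}^2\;=\;\norm{\Pi_x\Psi_{x-1}}^2\,,\qquad Q\;\deq\;\sum_xq_x\,.
\end{equation*}
Thus $Q$ is the expected number of spins that the carrier finds antiparallel to itself.

The height $\Gamma_x$ involves only sites to the right of $x$. It therefore commutes with $U_x^-$, and has the same distribution in $\Psi_x$ as in $\psi_s$. We correct it by the spin of the carrier:
\begin{equation*}
\rho_x\;\deq\;\Gamma_x+J^3+\tfrac12\sigma_x^3\,,\qquad\bar\rho_x\;\deq\;\Gamma_{x+1}+J^3+\tfrac12(\sigma_x^3+\sigma_{x+1}^3)\,.
\end{equation*}
The operator $\rho_x$ commutes with $L_x$, and $\bar\rho_x$ commutes with $L_x$, $L_{x+1}$ and $P_x$. We have
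\begin{equation}\label{rho}
\abs{\rho_x-\Gamma_x}\le\tfrac N2\,,\qquad\abs{\bar\rho_x-\Gamma_x}\le\tfrac{N+1}2\,.
\end{equation}

\begin{lemma}\label{lem:identity}
\begin{itemize}
\item[(i)] $Q$ does not depend on $s$, and $Q\le CN\log N$.
\item[(ii)] Let $f:\R\to\R$ be bounded, with $f(u)=0$ for large $u$, and put $\nabla f(u)\deq f(u+\frac12)-f(u-\frac12)$. Then $\Phi(s)\deq\sum_x\scalar{\Psi_x}{f(\rho_x)L_x\Psi_x}$ is a finite sum, and
\begin{equation}\label{identity}
\frac{d\Phi}{ds}\;=\;\frac1N\sum_x\scalar{\Psi_x}{\nabla f(\bar\rho_x)\,\mathcal J_x\Psi_x}\,,\qquad\mathcal J_x\deq i(\sigma_{x+1}^3-\sigma_x^3)P_x\,.
\end{equation}
\end{itemize}
\end{lemma}

The operator $\mathcal J_x$ is the usual spin current, since $i[H,\Gamma_x]=\mathcal J_x$. The point of \eqref{identity} is the factor $1/N$.

\begin{proof}
Write $1,2$ for the sites $x,x+1$, and omit the subscripts of $G_x$ and $P_x$. By \eqref{G},
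\begin{equation*}
G\;=\;1-L_1PL_1+\tfrac2N(1-L_1)\;=\;1-L_2PL_2+\tfrac2N(1-L_2)\,.
\end{equation*}
The first form gives
\begin{equation*}
[G,L_1]=(L_2-L_1)P\,,\qquad[G,\sigma_2^3L_1]=(\sigma_2^3L_2-L_1\sigma_1^3)P\,,
\end{equation*}
and the second gives the same formulas with $1$ and $2$ interchanged. Since $\sigma_1^3L_1+L_1\sigma_1^3=(4J^3+2\sigma_1^3)/N$, we obtain
\begin{equation}\label{comm}
[G,L_1+L_2]=0\,,\qquad[G,\sigma_2^3L_1-\sigma_1^3L_2]=\tfrac2N(\sigma_2^3-\sigma_1^3)P\,.
\end{equation}

Let $O_x\deq f(\rho_x)L_x$, for any bounded $f$. This operator commutes with $L_x$, and with $h_y$ for $y\ne x-1,x$. By the second form in \eqref{G}, $L_xh_{x-1}L_x$ differs from $G_{x-1}$ by a multiple of $\Pi_x$. Hence
\begin{equation}\label{derivative}
\begin{split}
\frac d{ds}\scalar{\Psi_x}{O_x\Psi_x}&\;=\;\scalar{\Psi_x}{i[G_x+h_{x-1},O_x]\Psi_x}\\
&\;=\;\scalar{\Psi_x}{i[G_x,O_x]\Psi_x}+\scalar{\Psi_{x-1}}{i[G_{x-1},O_x]\Psi_{x-1}}\,.
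\end{split}
\end{equation}

(i) We first take $s=0$. Far to the left, $q_x=0$. To the right of a fixed interval, the carrier meets only fresh down spins. Suppose that it is in the state with $J^3=\nu-j$, where $0\le\nu\le N-1$. Then the expectation of $L_x$ is $1-2\nu/N$, and that of $\Pi_x$ is $\nu/N$. The operator $L_x$ lowers $\nu$ by one with probability $4\frac\nu N(1-\frac\nu N)$, and leaves it unchanged otherwise. So $\nu$ performs a Markov chain, as in superradiant decay \cite{Dic}. Summing over the mean holding times gives
\begin{equation*}
Q\;\le\;C+\sum_{\nu=1}^{N-1}\frac{\nu/N}{4\frac\nu N(1-\frac\nu N)}\;=\;C+\frac N4\sum_{\nu=1}^{N-1}\frac1\nu\;\le\;CN\log N\,.
\end{equation*}
This argument applies to every local vector. It shows that $\Pi_xU_x^-\to0$ strongly as $\abs x\to\infty$, so that $q_x\to0$ at every time $s$.

Now take $f=1$ in \eqref{derivative}. By \eqref{comm}, $\partial_sq_x=I_x-I_{x-1}$, where $I_x\deq\scalar{\Psi_x}{i[G_x,\Pi_x]\Psi_x}$ satisfies $\abs{I_x}\le C\sqrt{q_x}$. Sum over $\abs x\le X$, integrate over time, and let $X\to\infty$. By dominated convergence, $Q$ is constant.

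(ii) Since $\Gamma_x\ge\abs x$ on $\psi_s$, the vectors $O_x\Psi_x$ and $O_x\Psi_{x-1}$ vanish for large $\abs x$. We may therefore sum \eqref{derivative} and regroup:
\begin{equation*}
\frac{d\Phi}{ds}\;=\;\sum_x\scalar{\Psi_x}{i[G_x,O_x+O_{x+1}]\Psi_x}\,.
\end{equation*}
We have $\rho_x=\bar\rho_x+\frac12\sigma_2^3$ and $\rho_{x+1}=\bar\rho_x-\frac12\sigma_1^3$. With $f_0(u)\deq\frac12(f(u+\frac12)+f(u-\frac12))$, it follows that
\begin{equation*}
O_x+O_{x+1}\;=\;f_0(\bar\rho_x)(L_1+L_2)+\tfrac12\nabla f(\bar\rho_x)(\sigma_2^3L_1-\sigma_1^3L_2)\,.
\end{equation*}
As $\bar\rho_x$ commutes with $G_x$, \eqref{identity} follows from \eqref{comm}.
\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Fix a large $t$, and define
\begin{equation*}
\kappa(y)\;\deq\;\sup_{0\le s\le t}\av{K_y+K_{-y}}_s\,,\qquad\mathcal M\;\deq\;\sup_{y\ge0}\frac{(y+\ell)\,\kappa(y)}{\ell^2}\,.
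\end{equation*}
Here and below $y$ is an integer. By \eqref{LR}, $\mathcal M$ is finite. We have to show that $\mathcal M\le C$. The main step is the estimate
\begin{equation}\label{truncated}
\av{\min(K_y,y)+\min(K_{-y},y)}_s\;\le\;C\,(1+\sqrt{\mathcal M})\,\frac{\ell^2}y\qquad(y\ge\ell,\ s\le t)\,.
\end{equation}
For $y\ge vt$ this follows from \eqref{LR}. For $\ell\le y\le vt$ we apply Lemma \ref{lem:identity} with
\begin{equation*}
N\;\deq\;\lceil t/y\rceil+1\,,\qquad f(u)\;\deq\;\min\big(\tfrac52y,\,(3y-u)_+\big)\,.
\end{equation*}
The function $f$ has slope $-1$ on $[y/2,3y]$ and is constant on either side. For large $t$,
\begin{equation}\label{parameters}
t/N\le y\,,\qquad N+2\le y/2\,,\qquad N+Q\le C\ell^2/y\,.
\end{equation}

\emph{Step 1. The quantity $\Phi$ measures an area.} Let
\begin{equation*}
\mathcal A(s)\;\deq\;\sum_x\av{f(\abs x)-f(\Gamma_x)}_s\,.
\end{equation*}
Every term is nonnegative, and $\mathcal A(0)=0$ for large $t$ because $\psi$ is local. For $y/2\le\pm x\le y$ we have $f(\abs x)-f(\Gamma_x)=\min(2K_x,3y-\abs x)\ge2\min(K_{\pm y},y)$. Hence the left side of \eqref{truncated} is at most $\mathcal A(s)/y$.

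Replacing $L_x$ by $1$ in $\Phi$ costs at most $5yQ$. Replacing $f(\rho_x)$ by $f(\Gamma_x)$ then costs at most $CyN$, by \eqref{rho}, since only $\abs x\le4y$ contribute. With \eqref{parameters} we get
\begin{equation}\label{area}
\mathcal A(s)\;\le\;\abs{\Phi(s)-\Phi(0)}+C\ell^2\,.
\end{equation}

\emph{Step 2. The flux.} Let $E_x$ be the projection onto $\sigma_x^3\ne\sigma_{x+1}^3$, and let $S_x\deq h_x/2$ be the projection onto the singlet. The current satisfies $\norm{\mathcal J_x}=2$ and $\mathcal J_x=\mathcal J_xE_x$. It anticommutes with $P_x$, so $\mathcal J_x=S_x\mathcal J_x+\mathcal J_xS_x$. All these operators commute with $\bar\rho_x$. By \eqref{rho} and \eqref{parameters}, $\abs{\nabla f(\bar\rho_x)}\le\ind(\Gamma_x\ge y/4)$. Thus, with $E_x'\deq\ind(\Gamma_x\ge y/4)E_x$,
\begin{equation*}
\big|\scalar{\Psi_x}{\nabla f(\bar\rho_x)\mathcal J_x\Psi_x}\big|\;\le\;4\,\norm{S_x\Psi_x}\,\norm{E_x'\Psi_x}\,.
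\end{equation*}
The nonnegative operator $\Pi_x+\Pi_{x+1}$ commutes with $S_x$, and it equals $1-1/N\ge\frac12$ on the range of $S_x$. Hence $\norm{S_x\Psi_x}^2\le2(q_x+q_{x+1})$. Next, $E_x'$ commutes with $U_{x-1}^-$, and $\Psi_x-\Psi_{x-1}=-2\Pi_x\Psi_{x-1}$. Hence $\norm{E_x'\Psi_x}\le\norm{E_x'\psi_s}+2\sqrt{q_x}$. By \eqref{identity} and the Cauchy-Schwarz inequality,
\begin{equation}\label{flux}
\Big|\frac{d\Phi}{ds}\Big|\;\le\;\frac CN\sqrt Q\,\big(\sqrt Z+\sqrt Q\big)\,,\qquad Z\;\deq\;\sum_x\av{E_x'}_s\,.
\end{equation}

\emph{Step 3. Counting sign changes.} Let $p\deq\lfloor y/16\rfloor\ge1$ and fix a neutral configuration. Each bond with $\abs x>p$ and $E_x=1$ touches a spin counted by $K_p$ or $K_{-p}$. So there are at most $2(K_p+K_{-p})$ such bonds. If some bond with $\abs x\le p$ has $E_x'=1$, then $\Gamma_x\ge4p$. This forces $\Gamma_p\ge2p$ and $K_p\ge p/2$, so the number of these bonds is at most $2p+1\le6K_p$. Therefore
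\begin{equation*}
Z\;\le\;8\kappa(p)\;\le\;C\mathcal M\,\ell^2/y\,.
\end{equation*}
Inserting this and \eqref{parameters} into \eqref{flux} gives $\abs{\Phi(s)-\Phi(0)}\le C(1+\sqrt{\mathcal M})\ell^2$ for $s\le t$. Together with \eqref{area} this proves \eqref{truncated}.

\emph{Step 4. Removing the truncation.} In every configuration,
\begin{equation*}
K_y\;\le\;4\sum_{k\ge0}\min(K_{2^ky},2^ky)\,.
\end{equation*}
If $K_y\le4y$, the term $k=0$ suffices. Otherwise choose $y'=2^ky$ with $2y'\le K_y\le4y'$, and note that $K_{y'}\ge K_y-y'\ge y'$. The same holds for $K_{-y}$. Summing \eqref{truncated} over the scales $2^ky$, we find $\kappa(y)\le C(1+\sqrt{\mathcal M})\ell^2/y$ for $y\ge\ell$. For $y<\ell$ we use $\kappa(y)\le\kappa(\lceil\ell\rceil)+2\lceil\ell\rceil$. Altogether $\mathcal M\le C(1+\sqrt{\mathcal M})$. Since $\mathcal M$ is finite, it is bounded by a constant independent of $t$.
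\end{proof}

\end{document}
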